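\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\girth}{\mathit{girth}}
\newcommand{\core}{\mathit{core}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\title{Computing the Girth of a Weighted Minor-Free Graph\\ in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{girth} of an edge-weighted graph is the weight of its lightest
cycle. Chang and Lu computed the girth of an $n$-node unweighted undirected
planar graph in $O(n)$ time and asked about graphs of bounded genus. For
weighted planar graphs, the best deterministic bound has been the
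$O(n\log\log n)$ of \L\k{a}cki and Sankowski. We give a deterministic
$h^{O(1)}n$-time algorithm for every undirected $K_h$-minor-free graph with
nonnegative real weights. Thus the weighted girth is computable in linear
time in every proper minor-closed class, and a minimum cut of a weighted
planar graph is computable in deterministic linear time. For graphs of genus
$g$ we obtain $O(n+g^2\log g)$ time without being given an embedding.
\end{abstract}

\section{Introduction}

Graphs in this paper are undirected and have nonnegative real edge weights.
We write $\girth(G)$ for the least weight of a cycle of $G$, which is
$\infty$ if $G$ is a forest. A graph is \emph{$K_h$-minor-free} if no sequence
of deletions and contractions turns it into the complete graph $K_h$. Planar
graphs are $K_5$-minor-free, and every minor-closed class other than the
class of all graphs excludes some $K_h$.

For unweighted $n$-node planar graphs, work of Djidjev~\cite{Djidjev},
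Chalermsook, Fakcharoenphol, and Nanongkai~\cite{CFN}, and Weimann and
Yuster~\cite{WY} led to the $O(n)$-time girth algorithm of Chang and
Lu~\cite{CL}. The $O(n\log n)$ bound of~\cite{WY} also holds for unweighted
graphs of bounded genus, and Chang and Lu asked whether their algorithm
extends to such graphs. For weighted planar graphs, the $O(n\log^2 n)$ bound
of~\cite{CFN} was lowered to $O(n\log n\log\log n)$ by Italiano, Nussbaum,
Sankowski, and Wulff-Nilsen~\cite{INSW} and to $O(n\log\log n)$ by
\L\k{a}cki and Sankowski~\cite{LS}. Recently Gholami, Hajiaghayi, and
Mittal~\cite{GHM} announced a linear-time Monte Carlo algorithm for weighted
minimum cut that succeeds with probability at least $2/3$. Planar duality
transfers this guarantee to the girth of a planar graph, but not of a
nonplanar one. We obtain linear time deterministically, for arbitrary
nonnegative weights and any excluded minor.

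\begin{theorem}\label{thm:main}
The girth of an $n$-node $K_h$-minor-free graph with nonnegative real edge
weights, and a cycle attaining it if it is finite, can be computed
deterministically in $h^{O(1)}n$ time.
\end{theorem}

The algorithm only adds and compares weights, and it need not be told $h$.

\begin{corollary}\label{cor:cut}
A minimum cut of an $n$-node planar graph with nonnegative real edge weights
can be computed deterministically in $O(n)$ time.
\end{corollary}

Theorem~\ref{thm:main} settles the bounded-genus case raised by Chang and Lu.
The dependence on the (orientable) genus can even be made additive.

\begin{theorem}\label{thm:genus}
Given an $n$-node weighted graph $G$ of genus $g$, but neither $g$ nor an
embedding, one can compute deterministically in $O(n+g)$ time a value $\gamma$
and a weighted graph $H$ with $O(g)$ nodes and edges such that
$\girth(G)=\min\{\gamma,\girth(H)\}$. Hence $\girth(G)$ is computable in
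$O(n+g^2\log(g+2))$ time.
\end{theorem}

A graph with $m$ edges has genus at most $m$. So, up to linear time, the girth
problem in genus $O(g)$ is equivalent to the girth problem on arbitrary graphs
with $O(g)$ edges. Our method also supports updates, for which \L\k{a}cki and
Sankowski~\cite{LS} obtained $n^{5/6}\log^{O(1)}n$ worst-case time per
operation in planar graphs.

\begin{theorem}\label{thm:dynamic}
Fix $h$. After $O(n\log n)$ preprocessing time, the girth of an $n$-node
weighted graph that remains $K_h$-minor-free under edge insertions and
deletions can be maintained deterministically in $O(\sqrt n\log n)$ amortized
time per update.
\end{theorem}

\emph{Related work.} For a fixed excluded minor, recursion on the separators of
Alon, Seymour, and Thomas~\cite{AST}, with one shortest-path computation per
separator node, finds the girth in $O(n^{3/2}\log n)$ time. We know of no
earlier linear-time algorithm even for unweighted graphs of bounded genus. For
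directed planar graphs, Mozes, Nikolaev, Nussbaum, and Weimann~\cite{MNNW}
achieve $O(n\log\log n)$ time. Our algorithm repeatedly shrinks the graph by a
constant factor, as do the spanning-tree algorithms of Cheriton and
Tarjan~\cite{CT} and Mare\v{s}~\cite{Mares}. The smaller graphs are a form of
the compressed certificates of Eppstein, Galil, Italiano, and
Spencer~\cite{EGIS}, whose sparsification scheme we follow for
Theorem~\ref{thm:dynamic}. Counting the branchings of a union of shortest paths
is a standard approach to preserving distances; see Coppersmith and
Elkin~\cite{CE} and Krauthgamer, Nguyen, and Zondiner~\cite{KNZ}.

\emph{Overview.} For fixed $h$, we delete a set $Z$ of at most $\eps n$ nodes
so that the graph falls into pieces of constant size. Cycles that lie in one
piece or meet $Z$ at most twice are examined by brute force. Any other lightest
cycle consists of lightest paths between nodes of $Z$. We keep such paths,
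discard everything else, and suppress the nodes of degree two.

This alone need not shrink the graph: a minor preserving all distances among
$k$ nodes of a planar graph may require $\Omega(k^2)$ nodes~\cite{KNZ}. However,
a path that is heavier than some cycle is useless for the girth. Our key fact
(Lemma~\ref{lem:linear}) is that the lightest paths among $k$ nodes \emph{whose
weights do not exceed the girth} branch at only $O(k)$ nodes. The remaining
graph therefore has $O(|Z|)$ nodes, with a constant independent of $\eps$.
For small $\eps$, a linear-time round halves the graph.

Section~\ref{sec:prelim} derives all the results above from one halving lemma.
Section~\ref{sec:framework} divides the proof of that lemma into three tasks,
which occupy Sections~\ref{sec:task1}--\ref{sec:task3}.
Section~\ref{sec:conclude} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

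Graphs are simple unless they are called multigraphs. Paths and cycles repeat no
node. In a multigraph, a loop or a pair of parallel edges is a cycle. We write
$w(A)$ for the total weight of a subgraph or edge set $A$, and $P[u,v]$ for the
subpath of a path $P$ between $u$ and $v$. To \emph{suppress} a node of degree
two is to replace it and its two edges by one edge of the same total weight.

\subsection{Minors, separators, and node splits}

Let $h\ge3$. We rely on two classical results.

\begin{lemma}[Kostochka~\cite{Kostochka}, Thomason~\cite{Thomason}]
\label{lem:density}
There is a positive integer $d=O(h\sqrt{\log h})$ such that every $n$-node
$K_h$-minor-free graph has at most $dn$ edges.
\end{lemma}

The letter $d$ keeps this meaning throughout.

\begin{lemma}[Alon, Seymour, and Thomas~\cite{AST}]\label{lem:separator}
Let $G$ be an $n$-node graph.
\begin{enumerate}
\item In time polynomial in $n$ and $h$, one can deterministically find either
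a $K_h$ minor of $G$ or a set $S$ of at most $h^{3/2}\sqrt n$ nodes such that
each component of $G-S$ has at most $2n/3$ nodes.
\item If $G$ is $K_h$-minor-free and $X\subseteq V(G)$, then $V(G)$ has a
partition $S,V_1,V_2$ such that $|S|\le h^{3/2}\sqrt n$, no edge joins $V_1$
to $V_2$, and $|X\cap V_i|\le 2|X|/3$ for $i=1,2$.
\end{enumerate}
\end{lemma}

To \emph{split} a node is to replace it by two nonadjacent nodes and distribute
its edges between them. An \emph{$(h,t)$-graph} is a graph that can be made
$K_h$-minor-free by at most $t$ splits. If it has $n$ nodes, then it has at most
$d(n+t)$ edges. The splits appear only in the analysis, and only
Theorem~\ref{thm:genus} needs $t>0$.

\subsection{Path families and summaries}

Let $\cP$ be a set of paths of a graph, each with at least one edge. It is
\emph{consistent} if $P[u,v]=Q[u,v]$ whenever $P,Q\in\cP$ both contain $u$ and
$v$. In particular, distinct members of a consistent family have distinct pairs
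of ends. Any family of subpaths of its members is again consistent. A \emph{key
node} of $\cP$ is an end of a member or a node of degree at least three in the
union of the members. Let $\core(\cP)$ be this union with all other nodes
suppressed.

\begin{lemma}\label{lem:core}
If $\cP$ is consistent, then $\core(\cP)$ is simple.
\end{lemma}
\begin{proof}
A member that contains a non-key node contains both edges of the union at that
node. Hence every edge of $\core(\cP)$ represents a subpath of a member. This
excludes loops, and consistency excludes parallel edges.
\end{proof}

\begin{definition}
Let $G$ be a multigraph and $X\subseteq V(G)$. A \emph{context} for $(G,X)$ is a
weighted multigraph $F$ that shares with $G$ no edge and no node outside $X$. A
pair $(H,\gamma)$ is a \emph{summary} of $(G,X)$ if
\begin{itemize}
\item $H$ is a multigraph obtained from a subgraph of $G$ by suppressing nodes,
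and $X\subseteq V(H)$;
\item $\gamma$ is $\infty$ or the weight of a cycle of $G$; and
\item every context $F$ for $(G,X)$ satisfies
\begin{equation}\label{eq:summary}
\girth(G\cup F)=\min\{\gamma,\ \girth(H\cup F)\}.
\end{equation}
\end{itemize}
\end{definition}
The first two conditions already imply ``$\le$'' in~(\ref{eq:summary}).

\begin{lemma}\label{lem:summary}
Summaries have the following properties.
\begin{enumerate}
\item If $(H,\gamma)$ is a summary of $(G,X)$ and $(H',\gamma')$ is a summary of
$(H,X)$, then $(H',\min\{\gamma,\gamma'\})$ is a summary of $(G,X)$.
\item Let $(H_i,\gamma_i)$ be a summary of $(G_i,X_i)$ for $i=1,2$, where $G_1$
and $G_2$ share no edge and no node outside $X_1\cap X_2$. If
$X\subseteq V(G_1\cup G_2)$ and $X\cap V(G_i)\subseteq X_i$ for $i=1,2$, then
$(H_1\cup H_2,\min\{\gamma_1,\gamma_2\})$ is a summary of $(G_1\cup G_2,X)$.
\item For any multigraph $G$, a summary of $(G,X)$ whose graph is simple can be
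computed in linear time.
\end{enumerate}
\end{lemma}
\begin{proof}
For Statement~1, apply~(\ref{eq:summary}) twice. For Statement~2, apply it to
$G_1$ with context $G_2\cup F$ and then to $G_2$ with context $H_1\cup F$. For
Statement~3, group parallel edges by radix sort and let $\gamma$ be the least
weight of a cycle with at most two edges. Delete the loops and keep one lightest
edge from each group. In any cycle of $G\cup F$ lighter than $\gamma$, each
deleted edge can be exchanged for the kept edge parallel to it.
\end{proof}

\subsection{Deriving the theorems from the main lemma}

\begin{lemma}[Main lemma]\label{lem:main}
For each $h$ there is a $\delta>0$ with $1/\delta=h^{O(1)}$ for which the
following holds. Given $h$, an $n$-node graph $G$, and $X\subseteq V(G)$, a
deterministic $h^{O(1)}n$-time algorithm either reports failure or returns a
summary $(H,\gamma)$ of $(G,X)$ in which $H$ is simple and has at most $n/2$
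nodes. It does not fail if $G$ is an $(h,\delta n)$-graph and $|X|\le\delta n$.
\end{lemma}

The algorithm also returns the cycle of weight $\gamma$ and the path of $G$
represented by each edge of $H$. We may repeat it as long as more than
$|X|/\delta$ nodes remain. Each new graph is a minor of the previous one, and the
running times decrease geometrically. By Lemma~\ref{lem:summary}(1), this proves
the following.

\begin{lemma}\label{lem:compress}
Given $h$, an $n$-node $K_h$-minor-free graph $G$, and $X\subseteq V(G)$, one can
compute in $h^{O(1)}n$ time a summary of $(G,X)$ whose graph is simple and has at
most $|X|/\delta$ nodes.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:compress} with $X=\emptyset$. The summary $(H,\gamma)$ has
no nodes, so~(\ref{eq:summary}) with the empty context gives $\girth(G)=\gamma$.
Expanding the cycle of weight $\gamma$ back through the rounds takes time linear
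in the total size of their graphs. If $h$ is unknown, start with the guess $3$
and double it after each failure. The guess stays below $2h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
We may assume that the graph is connected. Embed it in linear time~\cite{HT}. Its
inclusion-minimal cuts are the cycles of the dual, a planar multigraph with
$O(n)$ edges. Apply Lemma~\ref{lem:summary}(3) and Theorem~\ref{thm:main} to the
dual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Djidjev and Venkatesan~\cite{DV} proved that an $N$-node graph of genus at most
$g$ and maximum degree three becomes planar after deleting $O(\sqrt{gN})$ edges.
Consider any graph of genus at most $g$ with $n'$ nodes and $m'\le3n'+6g$ edges.
Fix an embedding. Replace each non-isolated node by a path with one node per
incident edge, in the order of the embedding. The result has genus at most $g$,
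maximum degree at most three, and $2m'$ non-isolated nodes. Delete $O(\sqrt{gm'})$
edges to make it planar, and contract the surviving edges of the new paths. Each
deleted path edge amounts to one split of an original node. Each deleted original
edge can be restored as an isolated edge at the cost of two splits. So the graph
is a $(5,O(\sqrt{gm'}))$-graph. Hence, for the $\delta$ belonging to $h=5$ and
some absolute constant $c_0$, it is a $(5,\delta n')$-graph whenever
$n'\ge c_0g$.

Now iterate Lemma~\ref{lem:main} on $G$ with $h=5$ and $X=\emptyset$ until it
fails or the graph is empty. All graphs encountered have genus at most $g$, so
the last one, $H$, has $O(g)$ nodes and edges. Lemma~\ref{lem:summary}(1) supplies
$\gamma$. Finally, $\girth(H)$ is found by computing, for each edge $uv$, the
distance between $u$ and $v$ in $H-uv$ with Dijkstra's algorithm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
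Bonnet, Korhonen, Le, Li, and Masa\v{r}\'ik~\cite{BKLLM} find, in deterministic
$O(N)$ time, $O(\sqrt N)$ nodes whose deletion from an $N$-node $K_h$-minor-free
graph leaves components with at most $2N/3$ nodes. Grouping the components
divides the graph into two edge-disjoint subgraphs that share only this
separator. Each has at most $3N/4$ nodes once $N$ exceeds a constant.

We work in phases of $\lceil\sqrt n\rceil$ updates. At the start of a phase,
divide the graph recursively down to constant size. This gives a binary tree of
height $O(\log n)$ with a subgraph $G_s$ at each tree vertex $s$. Each level has
total size $O(n)$, because the factors $1+O(N^{-1/2})$ have a bounded product
along every root-to-leaf path. During the phase, deleted edges are removed from
the graphs $G_s$, and inserted edges are kept in a separate graph $F$.

Let $X_s$ consist of the nodes of $G_s$ that lie in the separator of a proper
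ancestor of $s$ or are ends of edges inserted during the phase. Then
$|X_s|=O(\sqrt n)$. At $s$ we store a summary of $(G_s,X_s)$ of size $O(|X_s|)$.
By Lemmas~\ref{lem:summary} and~\ref{lem:compress}, it is computable from the
summaries at the children of $s$ in time linear in their size. Thus a phase is
initialized in $O(n\log n)$ time.

Deleting an old edge changes $G_s$ only along one root-to-leaf path. Each end $u$
of an inserted edge changes $X_s$ only along one path from the root, ending at a
leaf or at the first separator containing $u$. So an update requires recomputing
$O(\log n)$ summaries in $O(\sqrt n)$ time each. If $(H,\gamma)$ is the summary
at the root, then the girth is $\min\{\gamma,\girth(H\cup F)\}$. The multigraph
$H\cup F$ is a minor of the current graph of size $O(\sqrt n)$, so its girth takes
$O(\sqrt n)$ time by Lemma~\ref{lem:summary}(3) and Theorem~\ref{thm:main}.
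\end{proof}

\section{Framework: bridges and retained paths}\label{sec:framework}

We turn to Lemma~\ref{lem:main}, and first dispose of ties. Number the edges of
$G$ as $e_1,e_2,\ldots$. Of two distinct edge sets with equal weight, regard as
heavier the one containing the highest-numbered edge of their symmetric
difference. For all sufficiently small $\eta>0$, this is the order given by the
weights $w(e_i)+\eta2^i$. Our algorithm uses weights only to compare explicitly
listed edge sets, so with this rule it behaves as it would on the perturbed
weights. If its output satisfies~(\ref{eq:summary}) for all small $\eta>0$, then
it does so for $\eta=0$ by continuity. We therefore assume from now on that
\emph{the weights of $G$ are positive and distinct edge sets of $G$ have distinct
weights}. A comparison takes time polynomial in the sizes of the two sets.

Let $Z\subseteq V(G)$. The edges of $G$ are partitioned into \emph{$Z$-bridges}.
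An edge with both ends in $Z$ is a \emph{trivial} bridge. For each component $K$
of $G-Z$, the edges with an end in $K$ form a \emph{nontrivial} bridge. The
\emph{attachments} of a bridge are its nodes in $Z$. A \emph{$Z$-path} is a path
with two distinct ends in $Z$ and no internal node in $Z$. It lies in exactly one
bridge.

For distinct attachments $x,y$ of a bridge $B$, let $P_B(x,y)$ be the lightest
$Z$-path between them in $B$. Let $P(x,y)$ be the lightest of these paths over all
bridges attached to both $x$ and $y$. Let $\gamma_Z$ be the minimum of $\infty$
and the following values:
\begin{enumerate}
\item[(a)] $\girth(B)$, for each bridge $B$;
\item[(b)] $w(P(x,y))+w(P_B(x,y))$, for each path $P_B(x,y)\ne P(x,y)$.
\end{enumerate}
The two paths in~(b) lie in different bridges, so they form a cycle. Thus
$\gamma_Z$ is $\infty$ or the weight of a cycle of $G$. Let $\cR_Z$ be the family
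of paths $P(x,y)$ of weight less than $\gamma_Z$, which we call \emph{retained}.
Let $H_Z$ be $\core(\cR_Z)$ with the missing nodes of $Z$ added as isolated nodes.

\begin{lemma}\label{lem:correct}
For any graph $G$ and any $X\subseteq Z\subseteq V(G)$, the family $\cR_Z$ is
consistent, $H_Z$ is simple, and $(H_Z,\gamma_Z)$ is a summary of $(G,X)$.
\end{lemma}
\begin{proof}
Suppose that retained paths $P$ and $Q$ have $P[u,v]\ne Q[u,v]$, with $P[u,v]$ the
lighter. Substituting $P[u,v]$ for $Q[u,v]$ in $Q$ gives a lighter walk with no
internal node in $Z$. It contains a $Z$-path with the same ends as $Q$ and smaller
weight, which is impossible. So $\cR_Z$ is consistent, and $H_Z$ is simple by
Lemma~\ref{lem:core}.

Let $F$ be a context, and suppose that a lightest cycle $C$ of $G\cup F$ has
$w(C)<\gamma_Z$. The suppressed nodes lie outside $Z$, hence outside $F$. It thus
suffices to show that every edge $e$ of $C$ in $G$ lies on a retained path.

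Follow $C$ in both directions from $e$. We stay in the bridge of $e$ until we reach
$Z$. If $C$ had at most one node in $Z$, it would lie in that bridge, contrary
to~(a). So $e$ lies on a $Z$-path $Q\subseteq C$ of $G$. Let $x$ and $y$ be its
ends, let $R$ be the other path of $C$ between them, and let $P=P(x,y)$.

Suppose that $Q\ne P$, so that $w(P)<w(Q)$. If $R\ne P$, then $P\cup R$ contains a
cycle of weight at most $w(P)+w(R)<w(C)$, a contradiction. If $R=P$, then
$C=P\cup Q$. This gives $w(C)\ge\gamma_Z$, by~(a) if $P$ and $Q$ lie in the same
bridge and by~(b) otherwise, again a contradiction. Hence $Q=P$, and this path is
retained because $w(Q)\le w(C)<\gamma_Z$.
\end{proof}

Three tasks remain.
\begin{itemize}
\item \emph{Task 1.} Finding a small node set $Z$ all of whose bridges are small.
\item \emph{Task 2.} Computing the summary $(H_Z,\gamma_Z)$.
\item \emph{Task 3.} Bounding the size of $H_Z$ independently of the sizes of the
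bridges.
\end{itemize}

\section{Task 1: finding a node set with small bridges}\label{sec:task1}

We alternate the star contractions of Czygrinow, Ha\'n\'ckowiak, and
Wawrzyniak~\cite{CHW} with separator steps. This method is due to Levi and
Ron~\cite{LR}. We give a proof because we allow large degrees and splits.

\begin{lemma}\label{lem:task1}
For $0<\eps<1$ there is an integer $r=(h/\eps)^{O(1)}$, with $r\ge1/\eps$, for which
the following holds. Given an $n$-node graph $G$ with at most $2dn$ edges, one can
find in $r^{O(1)}n$ time a node set $Y$ such that every $Y$-bridge has at most $r^2$
edges. If $G$ is an $(h,n/r^4)$-graph, then $|Y|\le\eps n$.
\end{lemma}
\begin{proof}
Let $\Delta=\lceil8d/\eps\rceil$ and $r=\lceil(224\,d\Delta h^{3/2}/\eps)^2\rceil$.
The set $D$ of nodes of degree more than $\Delta$ has size at most
$4dn/\Delta\le\eps n/2$. We maintain a partition of $G-D$ into connected
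\emph{parts} of at most $r$ nodes, starting with singletons. An edge between two
different parts is \emph{outer}. We perform $\lceil8d\ln(8d/\eps)\rceil$ iterations
of the following steps.

\emph{Step 1: Merging.} Let $J$ be the simple graph obtained by contracting the
parts. The \emph{multiplicity} of an edge of $J$ is the number of outer edges it
represents. Each non-isolated node of $J$ selects an incident edge of largest
multiplicity, with ties broken by a fixed order of the edges. The smallest edge of a
cycle is never selected, so the selected edges form a forest. Root its trees and
classify its edges by the parity of their depth. Each class is a disjoint union of
stars. Take the class of larger total multiplicity and merge the parts of each of its
stars. A merged part has at most $r(1+\Delta r)\le2\Delta r^2$ nodes.

\emph{Step 2: Cutting.} Within each merged part, while some component has more than
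$r$ nodes, remove from it the separator of Lemma~\ref{lem:separator}(1). The
remaining components become parts, and the removed nodes become singleton parts. If a
$K_h$ minor is found instead, break the whole merged part into singletons.

In the end, let $Y$ consist of $D$ and one end of each outer edge. Each component of
$G-Y$ lies in a part, so each bridge has at most $\Delta r\le r^2$ edges. Every
iteration takes $r^{O(1)}n$ time.

Now let $G$ be an $(h,t)$-graph with $t=n/r^4$. Then $G-W$ is $K_h$-minor-free for
some set $W$ of at most $t$ nodes. Consider an iteration that starts with $c$ outer
edges and ends with $c'$.

Deleting from $J$ the parts that meet $W$ leaves a $K_h$-minor-free graph of total
multiplicity at least $c-\Delta rt$. By Lemma~\ref{lem:density}, its nodes can be
ordered so that each has at most $2d$ later neighbors. Hence the multiplicities
selected by the nodes of $J$ sum to at least $(c-\Delta rt)/(2d)$. An edge is selected
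at most twice, and we take the better of two classes. So Step~1 eliminates at least
$(c-\Delta rt)/(8d)$ outer edges.

In Step~2, charge the separator of an $N$-node component equally to its nodes, at most
$h^{3/2}/\sqrt N$ each. The values of $N$ at which a node is charged exceed $r$ and
shrink by a factor of at least $3/2$ each time. Its total charge is therefore at most
$6h^{3/2}/\sqrt r$. A minor can be found only in the at most $t$ merged parts that meet
$W$. So Step~2 creates at most $6\Delta h^{3/2}n/\sqrt r+2\Delta^2r^2t$ outer edges.
Since $\Delta rt+2\Delta^2r^2t\le3\Delta n/r\le\Delta h^{3/2}n/\sqrt r$, we get
\[
c'\le\Bigl(1-\frac1{8d}\Bigr)c+\frac{7\Delta h^{3/2}n}{\sqrt r}
\le\Bigl(1-\frac1{8d}\Bigr)c+\frac{\eps n}{32d}.
\]
Initially there are at most $2dn$ outer edges. After the last iteration there are at
most $2dn\cdot\eps/(8d)+\eps n/4=\eps n/2$, and thus $|Y|\le\eps n$.
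\end{proof}

\section{Task 2: computing the summary}\label{sec:task2}

\begin{lemma}\label{lem:task2}
If $G$ has $n$ nodes and $m$ edges and every $Z$-bridge has at most $r^2$ edges, where
$r\ge2$, then $(H_Z,\gamma_Z)$ can be computed in $r^{O(1)}(n+m)$ time.
\end{lemma}
\begin{proof}
A graph search lists the bridges. In each bridge $B$, we find a lightest cycle by one
shortest-path computation per edge. We find each $P_B(x,y)$ by a shortest-path
computation that avoids the other attachments. This takes $r^{O(1)}$ time per bridge.
Radix sort groups the resulting $r^{O(1)}m$ paths by their pairs of ends. Scanning the
groups and the cycles yields all paths $P(x,y)$ and a cycle of weight $\gamma_Z$, if
there is one. Another scan identifies the retained paths. Each comparison involves sets
of at most $2r^2$ edges. Finally, mark the edges of the retained paths and suppress the
non-key nodes, recording the path behind each new edge.
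\end{proof}

\section{Task 3: bounding the size of the summary}\label{sec:task3}

\begin{lemma}\label{lem:task3}
There is a $\lambda=h^{O(1)}$, with $\lambda\ge1$, such that
$|V(H_Z)|\le\lambda(|Z|+t)$ for every $(h,t)$-graph $G$ and every $Z\subseteq V(G)$.
\end{lemma}

Call a path \emph{short} in a graph if its weight is at most the girth of that graph.
Every retained path is short in its bridge. Section~\ref{sec:short} treats short paths
in a single graph, and Section~\ref{sec:sum} sums over the bridges.

\subsection{Short paths have few key nodes}\label{sec:short}

In this subsection, each family consists of short paths of a $K_h$-minor-free graph with
positive weights. The following lemma is the only place where shortness is exploited.

\begin{lemma}\label{lem:few}
Any family of $j$ short paths has at most $22dj$ key nodes.
\end{lemma}
\begin{proof}
Let $U$ be the union of the paths. We claim that
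\begin{equation}\label{eq:excess}
|E(U)|\le|V(U)|+9dj.
\end{equation}
This is clear for a forest, so let the girth be $\ell<\infty$. Orient each path. Group
its nodes by the value of $\lfloor4a/\ell\rfloor$, where $a$ is the weight of the prefix
ending at the node. This divides the path into at most five \emph{segments}, each of
weight less than $\ell/4$, joined by at most four edges. Let $U'$ be the union of all
segments, and let $A$ be the set of their first nodes. Then $V(U')=V(U)$ and $|A|\le5j$.

Let $\rho(v)$ be the distance from $A$ to $v$ in $U'$. Fix a corresponding shortest-path
forest, with one tree rooted at each node of $A$. If $u$ immediately precedes $v$ on a
segment, then $\rho(u)+w(uv)<\ell/4$ and $\rho(v)<\ell/4$. Hence every edge $uv$ of $U'$
satisfies
\[
\rho(u)+w(uv)+\rho(v)<\ell/2.
\]
A non-forest edge of $U'$ with both ends in one tree would close a cycle lighter than
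$\ell/2$. Two non-forest edges of $U'$ joining the same two trees would close a cycle
lighter than $\ell$. So contracting the trees turns $U'$ into a \emph{simple} graph on
$|A|$ nodes. By Lemma~\ref{lem:density}, $U'$ has at most $5dj$ non-forest edges. At most
$4j$ edges of $U$ lie outside $U'$, and~(\ref{eq:excess}) follows.

By~(\ref{eq:excess}), $\sum_v(\deg_U(v)-2)\le18dj$. No node of $U$ is isolated, and each
node of degree one is among the at most $2j$ ends. So at most $20dj$ nodes have degree
three or more. Adding the ends gives the bound.
\end{proof}

We need a bound in terms of the number $k$ of distinct ends, whereas there can be
$\binom k2$ paths. Call a family \emph{irredundant} if each member $P$ has a
\emph{private edge} $e_P$ that lies on no other member. We first beat the quadratic bound
for such families. Step~2 below is the sampling argument of Clarkson and Shor~\cite{CS}.
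Step~4 imitates the well-known probabilistic proof of the crossing lemma~\cite{ACNS}.

\begin{lemma}\label{lem:threehalves}
If $\cP$ is a consistent irredundant family of $p$ short paths with at most $k$ distinct
ends, then $p\le23(dk)^{3/2}$.
\end{lemma}
\begin{proof}
We may assume that $p>2dk$, and hence that $k\ge2$.

\emph{Step 1: Every node $v$ lies on at most $k$ members.} For a member $P$ through $v$,
let $x(P)$ be the end of $P$ such that $P[v,x(P)]$ contains $e_P$. If $x(P)=x(Q)$, then
$e_P$ lies on $Q$ by consistency, so $P=Q$.

\emph{Step 2: The number $I$ of pairs of members that share a node is at most $66dkp$.}
By consistency, the intersection of such a pair $\{P,Q\}$ is a path, possibly a single
node. Fix an end $v$ of this path as the \emph{witness} of the pair. Either $v$ is an end
of $P$ or $Q$, or it has degree at least three in $P\cup Q$.

Sample each member independently with probability $1/k$. Call the pair \emph{exposed} if
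the sampled members through its witness are exactly $P$ and $Q$. By Step~1, this has
probability at least $k^{-2}(1-1/k)^{k-2}\ge1/(3k^2)$. The witnesses of the exposed pairs
are distinct key nodes of the sample. Applying Lemma~\ref{lem:few} to the sample and
taking expectations gives $I/(3k^2)\le22dp/k$.

Say that two members \emph{cross} if they share a node but have four distinct ends.

\emph{Step 3: A subfamily with $k'$ distinct ends and no crossing pair has at most $dk'$
members.} Deleting $e_P$ cuts each member $P$ into two halves. Assign each half to the end
of $P$ that it contains. For an end $x$, let $V_x$ be the union of the halves assigned to
$x$, which is connected.

We claim that these subgraphs are disjoint. Suppose that a node $v$ lies on distinct
members $P$ and $Q$ of the subfamily. They have a common end $z$, and $P[z,v]=Q[z,v]$. This
common subpath contains neither $e_P$ nor $e_Q$. So the halves of $P$ and $Q$ containing $v$
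are both assigned to $z$, which proves the claim.

Contract each $V_x$. For every member $P$, the edge $e_P$ now joins the two nodes that
correspond to the ends of $P$. Distinct members have distinct pairs of ends, so these edges
form a simple minor on $k'$ nodes. Lemma~\ref{lem:density} bounds their number.

\emph{Step 4: Sampling the ends.} Choose each end independently with probability
$q=2dk/p<1$, and keep the members with both ends chosen. In expectation, at most $qk$ ends
are chosen, $q^2p$ members are kept, and at most $q^4I$ crossing pairs are kept. Discard one
member of each kept crossing pair and apply Step~3. This yields
\[
q^2p-q^4I\le dqk=q^2p/2.
\]
Hence $p\le2q^2I\le528\,d^3k^3/p$ by Step~2, and $528<23^2$.
\end{proof}

By the last two lemmas, the core of such a family has separators of size $o(k)$. A
recursion in the manner of Frederickson~\cite{Frederickson} therefore improves the bound to
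a linear one.

\begin{lemma}\label{lem:linear}
There is a $\mu=O(h^3d^5)$ such that every consistent family of short paths with at most $k$
distinct ends has at most $\mu k$ key nodes.
\end{lemma}
\begin{proof}
Let $f(k)$ be the largest size of a consistent irredundant family of short paths with at most
$k$ ends, over all $K_h$-minor-free graphs with positive weights. It suffices to prove that
$f(k)=O(h^3d^4k)$. Indeed, a minimal subfamily with the same union as the given family is
irredundant. By Lemma~\ref{lem:few}, the given family then has at most $k+22d\,f(k)$ key
nodes.

Let $\cP$ attain $f(k)$, and let $X$ be its set of ends. View $\cP$ as a family of paths of
$\core(\cP)$. This graph is simple and $K_h$-minor-free, and its girth is no smaller than that
of the original graph. So the family is still consistent, irredundant, and short. By
Lemmas~\ref{lem:few} and~\ref{lem:threehalves}, $\core(\cP)$ has at most $23^2d^{5/2}k^{3/2}$
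nodes. Lemma~\ref{lem:separator}(2) partitions them into $S,V_1,V_2$ with
$|X\cap V_i|\le2k/3$ and
\[
|S|\le\beta k^{3/4},\qquad\text{where }\beta=23h^{3/2}d^{5/4}.
\]
Replace each member by its maximal subpath that contains its private edge and has no internal
node in $S$. For some $i\in\{1,2\}$, this subpath lies in $V_i\cup S$ and has both ends in
$(X\cap V_i)\cup S$. The subpaths are distinct and form a consistent irredundant family of
short paths. With $k_i=|X\cap V_i|+|S|$, we obtain
\begin{equation}\label{eq:recurrence}
f(k)\le f(k_1)+f(k_2),\qquad k_1+k_2\le k+2\beta k^{3/4}.
\end{equation}
If $k\ge k_0=(12\beta)^4$, then $|S|\le k/12$, so $k_1,k_2\le3k/4$.

Let $\varphi_j$ be the maximum of $f(k)/k$ over the integers $1\le k\le(4/3)^jk_0$.
Lemma~\ref{lem:threehalves} gives $\varphi_0\le23d^{3/2}\sqrt{k_0}=O(h^3d^4)$.
Applying~(\ref{eq:recurrence}) for $(4/3)^jk_0<k\le(4/3)^{j+1}k_0$ gives
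\[
\varphi_{j+1}\le\varphi_j\Bigl(1+\tfrac16(3/4)^{j/4}\Bigr).
\]
The product of these factors over all $j\ge0$ is an absolute constant, so $f(k)=O(h^3d^4k)$.
\end{proof}

\subsection{Summing over the bridges}\label{sec:sum}

\begin{lemma}\label{lem:bridges}
Let $G$ be a $K_h$-minor-free graph with positive weights, and let $Z\subseteq V(G)$. If $\cP$
is a consistent family of $Z$-paths, each short in its $Z$-bridge, then at most
$\mu d(d+1)|Z|$ key nodes of $\cP$ lie outside $Z$.
\end{lemma}
\begin{proof}
Let $\cB$ be the set of nontrivial bridges that contain a member, and choose one member in each.
The chosen paths are internally disjoint and have distinct pairs of ends. They yield a simple
minor with node set $Z$ and $|\cB|$ edges, so $|\cB|\le d|Z|$.

Let $a(B)$ be the number of attachments of $B$. Contract the component of $G-Z$ in each
$B\in\cB$, and keep one edge from it to each attachment. This is a simple minor on $|Z|+|\cB|$
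nodes, so
\[
\sum_{B\in\cB}a(B)\le d(|Z|+|\cB|)\le d(d+1)|Z|.
\]
A key node outside $Z$ lies in a unique $B\in\cB$ and is a key node of the family of members
contained in $B$. By Lemma~\ref{lem:linear}, applied in the graph $B$, there are at most
$\mu\,a(B)$ such nodes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:task3}]
For $t=0$, apply Lemma~\ref{lem:bridges} to $\cR_Z$. In general, let $G^*$ be a $K_h$-minor-free
graph obtained from $G$ by at most $t$ splits, and identify its edges with those of $G$. Let $W$
be the set of nodes of $G$ that were split. Let $Z^*$ be the set of nodes of $G^*$ that arise from
$Z\cup W$. Then $|W|\le t$ and $|Z^*|\le|Z|+2t$.

Cut the retained paths at their internal nodes in $W$. In $G^*$, the pieces form a family $\cP$ of
$Z^*$-paths. It is consistent, because two pieces that share two nodes in $G^*$ share the
corresponding nodes in $G$, and hence all edges between them.

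Since $G^*-Z^*=G-(Z\cup W)$, the edges of each $Z^*$-bridge $B^*$ lie in a single $Z$-bridge $B$ of
$G$. A cycle of $B^*$ is a closed trail in $B$, so $\girth(B^*)\ge\girth(B)\ge\gamma_Z$. Thus
Lemma~\ref{lem:bridges} applies to $G^*$, $Z^*$, and $\cP$. Every node of $H_Z$ outside $Z\cup W$ is
a key node of $\cP$ outside $Z^*$. Therefore
\[
|V(H_Z)|\le|Z|+t+\mu d(d+1)(|Z|+2t),
\]
and $\lambda=1+2\mu d(d+1)$ suffices.
\end{proof}

The three tasks now combine to give the main lemma.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $\eps=1/(6\lambda)$, take $r$ from Lemma~\ref{lem:task1}, and let $\delta=r^{-4}\le\eps$. Both
$r$ and $1/\delta$ are $h^{O(1)}$. If $G$ has more than $2dn$ edges, report failure. Otherwise compute
$Y$ by Lemma~\ref{lem:task1} and let $Z=X\cup Y$. Each $Z$-bridge lies in a $Y$-bridge, so
Lemma~\ref{lem:task2} computes $(H_Z,\gamma_Z)$ in $h^{O(1)}n$ time. By Lemma~\ref{lem:correct}, this
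is a summary of $(G,X)$ and $H_Z$ is simple. Return it if $|V(H_Z)|\le n/2$, and report failure
otherwise.

Suppose that $G$ is an $(h,\delta n)$-graph and $|X|\le\delta n$. Then $G$ has at most $2dn$ edges and
$|Y|\le\eps n$. Lemma~\ref{lem:task3} gives
\[
|V(H_Z)|\le\lambda(|X|+|Y|+\delta n)\le3\lambda\eps n=n/2,
\]
so the algorithm does not fail.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

Theorem~\ref{thm:main} has the optimal dependence on $n$ for every proper minor-closed class of
undirected graphs. The constants and the exponent of $h$ that come out of our proof are large, and we
have not optimized them.

We do not improve the $O(n\log\log n)$ bound~\cite{MNNW} for directed planar graphs, and the directed
analogue of Lemma~\ref{lem:linear} is false. Direct the rows of a $k\times k$ grid rightward and its
columns downward. The digraph is acyclic, so all its paths are short. Its rows and columns form a
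consistent family with fewer than $4k$ ends and with $k^2$ key nodes. Whether the directed planar girth
can be computed in linear time remains open.

\end{document}
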